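\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[shortlabels]{enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newcommand{\tw}{\mathrm{tw}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\mc}{\mathrm{mc}}

\title{Tree-width and the complexity of counting in sparse random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
The independent sets of the random graph $G(n,p)$ with $p=\frac{1+\epsilon}{n}$ can typically be counted in time exponential in $\epsilon^3n$, which in the weakly supercritical regime is the order of its tree-width. We show that typical random graphs are almost as hard as this bound allows. For small constant $\epsilon$, and throughout the weakly supercritical regime, any algorithm that finds the exact count with probability bounded away from zero can be used to decide every instance of $3$-SAT with $(\epsilon^3n)^{1-O(\epsilon)-o(1)}$ clauses. Hence, if $3$-SAT with $\ell$ clauses needs time $\exp(\ell^{1-o(1)})$, then dynamic programming on a tree-decomposition is essentially optimal for these graphs. When $\epsilon\le c/\log n$ we prove, without any complexity assumption, that the typical-case exponent of the problem equals the worst-case exponent of $\#3$-SAT.
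\end{abstract}
\maketitle

\section{Introduction}
\subsection{Background and motivation}
Much of the interest in the \emph{tree-width} $\tw(G)$ of a graph comes from algorithms. A basic example is the number $i(G)$ of independent sets of an $n$-vertex graph. Computing it is $\#\mathrm P$-hard, but dynamic programming does so in time $2^{O(\tw(G))}n^{O(1)}$.

For the binomial random graph $G(n,p)$, the reach of this method is well understood. Below the critical point $p=\frac1n$ the tree-width is bounded with high probability (whp). Following work of Kloks \cite{Kloks} and Gao \cite{Gao}, it was shown by Lee, Lee and Oum \cite{LLO} that it is linear in $n$ when $p=\frac dn$ for any fixed $d>1$; see also Perarnau and Serra \cite{PS}. Do, Erde and Kang described the transition between the two.

\begin{theorem}[\cite{DEK}]\label{t:DEK}
Let $p=\frac{1+\epsilon}{n}$. Whp the following hold:
\begin{enumerate}[(i)]
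\item If $\epsilon>0$ is a small constant, then $\tw(G(n,p))$ is $O(\epsilon^3n)$ and $\Omega\big(\epsilon^3n/\log\frac1\epsilon\big)$;
\item If $\epsilon=o(1)$ and $\epsilon^3n\to\infty$, then $\tw(G(n,p))=\Theta(\epsilon^3n)$.
\end{enumerate}
\end{theorem}

Thus $i(G(n,p))$ can whp be computed in time $2^{O(\epsilon^3n)}n^{O(1)}$. The lower bounds in Theorem \ref{t:DEK}, however, limit only one kind of algorithm. They leave open whether a typical random graph really is this difficult.

In the worst case, Marx \cite{Marx} gave evidence that tree-width cannot be beaten by more than a logarithmic factor in the exponent. In his setting the constraints placed on the graph are chosen by an adversary. On average, the main tool is Lipton's random self-reduction \cite{Lipton}, which needs random weights from a large set. For instance, Gamarnik and K{\i}z{\i}lda\u{g} \cite{GK} used it for the Sherrington--Kirkpatrick model. For unweighted graphs, Goldreich and Rothblum \cite{GR} and Boix-Adser\`a, Brennan and Bresler \cite{BBB} gave worst-case to average-case reductions for counting cliques of a fixed size, where the running times are polynomial. We are not aware of an earlier lower bound, based on worst-case hardness, that comes close to the tree-width bound for an unweighted sparse random graph.

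\subsection{Main results}
Throughout, $p=\frac{1+\epsilon}{n}$ and
\[
N:=\epsilon^3n\to\infty .
\]
Here $\epsilon=\epsilon(n)>0$ is rational and computable in time polynomial in $n$. As in Theorem \ref{t:DEK}, it is either constant or $o(1)$. We call a randomised algorithm $\A$ \emph{successful} if there is a constant $s>0$ such that, for all large $n$, it outputs $i(G(n,p))$ with probability at least $s$. So $\A$ may give wrong answers on most graphs. A \emph{reduction} is a bounded-error randomised algorithm that runs in time polynomial in $n$ and may call $\A$ on $n$-vertex graphs.

Our main result is a reduction from worst-case instances whose size is almost the tree-width.

\begin{theorem}\label{t:main}
There is an absolute constant $c>0$ with the following property. Fix $0<\delta\le\frac14$, let $\epsilon\le c\delta$, and let $\A$ be successful. Then there is a reduction which, for all large $n$, decides the satisfiability of every $3$-CNF formula with at most $N^{1-\delta}$ clauses.
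\end{theorem}

Closer to the critical window only a logarithmic factor is lost, and we can also count.

\begin{theorem}\label{t:count}
There is an absolute constant $c>0$ with the following property. Let $\epsilon\le c/\log n$ and let $\A$ be successful. Then there is a reduction which, for all large $n$, counts the satisfying assignments of every $3$-CNF formula with at most $cN/\log N$ clauses.
\end{theorem}

To express these results as running times, let $\alpha$ be the infimum of those $a$ for which $3$-SAT with $\ell$ clauses has a bounded-error randomised algorithm with running time $\exp(O(\ell^a))$. Define $\beta$ in the same way for $\#3$-SAT, so that $\alpha\le\beta\le1$.

\begin{corollary}\label{c:exp}
Suppose that $N=(\log n)^{\omega(1)}$ and $N(n+1)\le2N(n)$, and that $\epsilon$ is sufficiently small. Let $\kappa$ be the infimum of those $a>0$ for which there is a successful algorithm with running time $\exp(O(N^a))$. Then:
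\begin{enumerate}[(i)]
\item If $\epsilon$ is constant, then $(1-C\epsilon)\alpha\le\kappa\le\beta$, where $C$ is an absolute constant;
\item If $\epsilon=o(1)$, then $\alpha\le\kappa\le\beta$;
\item If $\epsilon\le c/\log n$, then $\kappa=\beta$.
\end{enumerate}
\end{corollary}

All of these statements are unconditional. If $\alpha=1$, then in the weakly supercritical regime Theorem \ref{t:DEK} and part (ii) show that the time needed for a typical instance is
\[
\exp\big(\tw(G(n,p))^{1+o(1)}\big).
\]
The hypothesis $\alpha=1$ follows from the randomised exponential time hypothesis \cite{IPZ}, but it is much weaker, since it allows algorithms with running time $2^{\ell/(\log\ell)^{C}}$ for every $C$. We do not use the exponential time hypothesis itself, of which a refutation has recently been claimed (see \cite{DL}).

Theorem \ref{t:count} also locates the end of polynomial time. A polynomial-time successful algorithm exists when $N=O(\log n)$. If $\beta=1$, there is none when $N=\Theta((\log n)^{1+\eta})$ for a fixed $\eta>0$.

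\subsection{Techniques and outline of the paper}
The random graph has no weights, but it can simulate them. A long path in its $2$-core acts on the two endpoints through a $2\times2$ transfer matrix. Sliding pendant leaves along the path preserves the distribution of $G(n,p)$ and changes this matrix. By expansion in $\mathrm{SL}_2(\F_q)$ \cite{BG,SGV}, logarithmically many leaves make the matrix almost uniform modulo a prime $q$, subject to its determinant. We then use self-correction along random curves, in the list-decoding form of \cite{CPS,STV}, to replace such paths by arbitrary matrices.

When $\epsilon\le c/\log n$, most paths are long enough. We can then cut out a large expander and embed a formula in it as a minor, in the spirit of \cite{Marx}.

For larger $\epsilon$ the long paths are rare, and no useful part of the graph can be cut out with them. This is the main difficulty. We find instead a subdivided expander on which long paths occur at regular intervals, and whose surroundings are disjoint trees up to a radius much greater than the interval. The stretches between the long paths transmit information only weakly, and we undo this by placing inverse matrices on the long paths. This also amplifies the influence of the rest of the graph. However, decay of correlations on trees (as in Weitz \cite{Weitz}) makes that influence negligible even after amplification. The resulting approximations suffice to approximate a maximum cut, and a PCP of nearly linear size completes the proof.

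Section \ref{s:pre} collects the results that we quote, and Section \ref{s:self} contains the self-correction argument. We prove Theorem \ref{t:main} in Section \ref{s:general}, and Theorem \ref{t:count} and Corollary \ref{c:exp} in Section \ref{s:weak}. Open problems are discussed in Section \ref{s:disc}.

\subsection*{Notation}
Logarithms without a subscript are natural. Rows and columns of $2\times2$ matrices are indexed by $\{0,1\}$. A matrix attached to an edge is transposed when the edge is traversed backwards. We always assume that $n$ is large.

\section{Preliminaries}\label{s:pre}
The \emph{core} of $G$ will mean the $2$-core of its largest component. The \emph{kernel} $K$ is the multigraph obtained from the core by suppressing the vertices of degree two. We identify each kernel edge with the corresponding path in $G$, and its \emph{length} is the length of this path. Deleting the edges of the core leaves a \emph{pendant tree} at each core vertex.

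\begin{theorem}[{\cite[Theorem 2]{DKLP}, \cite[Theorem 1]{DLP}}]\label{t:model}
Let $\mu<1$ satisfy $\mu e^{-\mu}=(1+\epsilon)e^{-(1+\epsilon)}$. Every graph property that holds whp in the following model holds whp for the largest component of $G(n,p)$.
\begin{enumerate}[(1)]
\item Let $\nu$ be normal with mean $1+\epsilon-\mu$ and variance $\frac1{\epsilon n}$ (or $\frac1n$, if $\epsilon$ is constant). Take $n$ independent Poisson$(\nu)$ variables, keep those that are at least three, and condition on their sum being even. Let $K$ be the configuration multigraph with these degrees.
\item Replace the edges by paths of independent lengths, equal to $j\ge1$ with probability $\mu^{j-1}(1-\mu)$.
\item Attach an independent Poisson$(\mu)$ Galton--Watson tree to every vertex.
\end{enumerate}
\end{theorem}

We label the vertices of this model uniformly at random. By Markov's inequality, a randomised procedure that succeeds whp in the model also succeeds whp on $G(n,p)$.

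For small $\epsilon$ we have $1-\epsilon<\mu<1-\frac\epsilon2$, and whp $\nu=(2+O(\epsilon)+o(1))\epsilon$. Write $d(K)$ for the sum of the degrees of $K$. By Chebyshev's inequality, whp
\begin{equation}\label{e:deg}
3N\le d(K)\le5N\qquad\text{and}\qquad\sum_{v\colon d_K(v)\ge4}d_K(v)^3\le\frac{d(K)}{1000}.
\end{equation}
When working in the model we condition on such a degree sequence.

\begin{lemma}\label{l:sparse}
There is an absolute constant $\gamma\in(0,\frac1{10})$ such that the following holds. Suppose that a random multigraph on $m\to\infty$ vertices is exposed in steps. Suppose that, for each set $W$ of at most $\frac m{10}$ vertices, at most $3|W|$ steps can create an edge inside $W$, and each does so with conditional probability at most $400|W|/m$. Then whp
\begin{equation}\label{e:sparse}
\text{every non-empty set $W$ of at most $\gamma m$ vertices spans fewer than $1.2|W|$ edges.}
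\end{equation}
\end{lemma}
\begin{proof}
The failure probability is at most
\[
\sum_{1\le w\le\gamma m}\left(\frac{em}w\right)^w2^{3w}\left(\frac{400w}m\right)^{1.2w}=\sum_{1\le w\le\gamma m}\left(O(1)\left(\frac wm\right)^{0.2}\right)^w=o(1).\qedhere
\]
\end{proof}

Call a simple graph on $m$ vertices \emph{rich} if it has maximum degree at most three, has at least $1.4m$ edges, and satisfies \eqref{e:sparse}. An algorithm of Krivelevich \cite[Theorem 2]{Kriv} finds an expander of linear size in a rich graph. Applying the algorithm of Chuzhoy and Nimavat \cite[Theorem 1.1]{CN} to this expander gives the following.

\begin{theorem}[\cite{Kriv,CN}]\label{t:minor}
There are a constant $c_*>0$ and a randomised polynomial-time algorithm which, given a rich graph $\Lambda$ on $m$ vertices and a graph $H$ with $|V(H)|+|E(H)|\le c_*m/\log m$, whp finds the branch sets of an $H$-minor in $\Lambda$.
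\end{theorem}

Write $\mc(H)$ for the size of a maximum cut. The next statement combines the PCP of nearly linear size \cite[Theorem 8.1]{Dinur} with the approximation-preserving reductions of \cite{PY,AK}, which have linear size.

\begin{theorem}[\cite{Dinur,PY,AK}]\label{t:pcp}
There is a constant $\gamma_0>0$ with the following property. A $3$-CNF formula with $\ell$ clauses can be transformed in polynomial time into a graph $H$ with maximum degree at most three, no isolated vertices and $\ell(\log\ell)^{O(1)}$ edges, such that the satisfiability of the formula can be decided in polynomial time from any cut of size at least $(1-\gamma_0)\mc(H)$.
\end{theorem}

We also need two algebraic results. The first is due to Bourgain and Gamburd \cite{BG} for integer matrices. The version below follows from \cite[Theorem 1]{SGV} and strong approximation \cite{MVW}.

\begin{theorem}\label{t:BG}
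Let $S\subseteq\mathrm{SL}_2(\mathbb Z[\frac12])$ be a finite symmetric set generating a Zariski-dense subgroup of $\mathrm{SL}_2$. Then the Cayley graphs of $\mathrm{SL}_2(\F_q)$ with respect to $S$, over all sufficiently large primes $q$, form a family of expanders.
\end{theorem}

\begin{theorem}[\cite{Sudan}]\label{t:sudan}
Fix $a>0$ and let $j=o(q)$. At most $O(1/a)$ polynomials of degree at most $j$ agree with a given function $\F_q\to\F_q$ on $aq$ or more points, and they can be found in time polynomial in $q$.
\end{theorem}

Finally, for a graph $\Lambda$ and a family $Y=(Y_e)_{e\in E(\Lambda)}$ of $2\times2$ matrices, let
\[
Z_\Lambda(Y):=\sum_{\sigma\in\{0,1\}^{V(\Lambda)}}\ \prod_{e=uv\in E(\Lambda)}Y_e(\sigma_u,\sigma_v).
\]

\section{Self-correction on long edges}\label{s:self}
For a core vertex $w$, let $i_0(w)$ and $i_1(w)$ be the numbers of independent sets of its pendant tree that omit and contain $w$, respectively. Put
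\[
\Delta_w:=\diag(i_0(w),i_1(w)),\qquad X:=\begin{pmatrix}1&1\\1&0\end{pmatrix}.
\]
Let $e$ be a kernel edge which is not a loop. List its interior vertices as $w_1,\dots,w_j$, starting from the end with the smaller label. Its \emph{transfer matrix} is
\[
M_e(G):=X\Delta_{w_1}X\cdots\Delta_{w_j}X.
\]
The entries count the independent sets on the interior of $e$ and its pendant trees that are compatible with given states of the two ends.

The \emph{blocks} of $e$ are the triples $(w_{3i-2},w_{3i-1},w_{3i})$. A block is \emph{active} if one of its pendant trees is a single edge and the other two are trivial. A \emph{move} reattaches the leaf of an active block to any of the three vertices of that block. Moves preserve the core, the set of active blocks, the determinants $\eta_e:=\det M_e(G)\ne0$, and the probability of $G$ in $G(n,p)$.

\begin{lemma}\label{l:mix}
There is an absolute constant $C_0$ such that the following holds. Suppose that $e$ has at least $t:=\lceil C_0\log n\rceil$ active blocks, and let $q\in[n^{10},2n^{10}]$ be a prime not dividing $\eta_e$. Place the leaves of the active blocks independently and uniformly. Then $M_e(G)\bmod q$ is within total variation distance $n^{-10}$ of a uniformly random matrix of determinant $\eta_e$.
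\end{lemma}
\begin{proof}
Let $\Delta=\diag(2,1)$. An active block contributes one of the factors $Q_j=X^j\Delta X^{3-j}$ with $j\in\{1,2,3\}$. We have $Q_2Q_1^{-1}=XgX^{-1}$ and $Q_3Q_2^{-1}=X^2gX^{-2}$, where
\[
g=X\Delta X^{-1}\Delta^{-1}=\begin{pmatrix}1/2&1\\0&2\end{pmatrix}.
\]
The eigenvectors of $g$ are $(1,0)$ and $(2,3)$, and those of $XgX^{-1}$ are $(1,1)$ and $(5,2)$. So the Zariski closure of the group generated by these two matrices contains two tori with no common eigenvector. A proper connected algebraic subgroup of $\mathrm{SL}_2$ is solvable, and therefore has a common eigenvector. Hence the matrices $Q_iQ_j^{-1}$ generate a Zariski-dense subgroup.

Consider the space of functions on $\mathrm{GL}_2(\F_q)$ that sum to zero on each fibre of the determinant, with the $\ell^2$-norm. Left translations are isometries of this space. Let $U$ be the average of the translations by $Q_1,Q_2,Q_3$. Then $UU^*$ is positive semidefinite, and it is the average of the translations by the $Q_iQ_j^{-1}$. By Theorem \ref{t:BG}, $\|U\|\le1-c'$ for an absolute constant $c'>0$.

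The factors of $M_e(G)$ outside the active blocks are fixed, and they are invertible modulo $q$. Hence the total variation distance in question is at most $q^{3/2}(1-c')^t$, and the lemma follows.
\end{proof}

Call $e$ \emph{long} if it has at least $t$ active blocks. In the model of Theorem \ref{t:model}, blocks are active independently with probability $3\mu e^{-4\mu}>0.05$. So an edge with at least $100t$ interior vertices is long whp. It follows that, given $K$, the edges other than loops are long independently, with probability
\begin{equation}\label{e:theta}
\theta\ge(1-o(1))\mu^{100t}.
\end{equation}

Given a set $F$ of long edges, let $G_F$ be obtained from $G$ by deleting their interior vertices together with the pendant trees of those vertices. For matrices $M=(M_e)_{e\in F}$ define
\[
P(M):=\sum_{\sigma}\ \prod_{e=uv\in F}M_e(\sigma_u,\sigma_v),
\]
where $\sigma$ ranges over the indicator functions of the independent sets of $G_F$. Then $P$ is linear in each matrix, and its value at the transfer matrices is $i(G)$. Note that $|F|\le n$.

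We call a randomised procedure \emph{invariant} if, for each outcome of its coins, its output is unchanged by moves.

\begin{proposition}\label{p:self}
Let $\A$ be successful with probability at least $s$. Let $G=G(n,p)$, and let a set $F$ of long edges be chosen by an invariant procedure. There is a randomised polynomial-time algorithm, making calls to $\A$, which answers queries $M$ whose entries are rationals of at most $n^2$ bits, and which has the following property. Suppose that at most $n^2$ queries are made, possibly adaptively, by an algorithm that does not inspect the positions of the leaves in the active blocks of $F$. Then with probability at least $\frac s2-o(1)$, every query $M$ is answered by $P(M)$.
\end{proposition}
\begin{proof}
Let $\G$ be the set of graphs obtained from $G$ by moves in the blocks of $F$. By invariance, conditioned on $\G$ and on the coins that chose $F$, the graph $G$ is uniform in $\G$. The polynomial $P$ is the same for all members of $\G$.

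Run $\A$ once on $G$. With probability at least $\frac s2$, the answer is correct and, in addition, $\A$ has success probability at least $\frac s2$ on a uniform member of $\G$. Fix a class $\G$ with the latter property. We describe an algorithm which, given a uniform $G\in\G$ and the true value $i(G)$, errs on any fixed query with probability $O(n^{-5})$. This suffices, since the sequence of queries that arises from correct answers is independent of $G$ given $\G$.

By linearity we may assume that the entries of $M$ are integers. The value $P((M_e+zI)_{e\in F})$ is a polynomial in $z$ of degree at most $n$. By interpolating from $n+1$ large values of $z$, we may assume that all $M_e(0,0)$ are non-zero. The values to be computed have $O(n^3)$ bits. So, by the Chinese remainder theorem, it is enough to find each of them modulo $O(n^3)$ primes $q\in[n^{10},2n^{10}]$, which we choose to divide none of the numbers $\eta_e$ and $M_e(0,0)$. It remains to treat one such prime with error probability $O(n^{-9})$.

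For $z=(a_e,b_e,r_e)_{e\in F}$, let $\widetilde P(z)$ be the value of $P$ at the matrices
\[
B_e(z):=\begin{pmatrix}1&a_e\\b_e&a_eb_e+\eta_er_e^2\end{pmatrix}.
\]
This is a polynomial over $\F_q$ of degree at most $2n$. The map $(a_e,b_e,r_e)\mapsto r_e^{-1}B_e(z)$ is a bijection from the triples with $r_e\ne0$ to the matrices with determinant $\eta_e$ and non-zero $(0,0)$-entry. Define $z(G)$ by $M_e(G)=r_e^{-1}B_e(z(G))$ for all $e\in F$, when this is possible. By Lemma \ref{l:mix}, $z(G)$ is within total variation distance $O(n^{-9})$ of a uniform point of $\F_q^{3|F|}$. Moreover,
\begin{equation}\label{e:anchor}
\widetilde P(z(G))=i(G)\prod_{e\in F}r_e.
\end{equation}

This gives a way to guess $\widetilde P(z)$ at any point $z$. Sample a uniform $G'\in\G$ with $z(G')=z$, if there is one, and return $\A(G')\prod_er_e$. The sampling takes polynomial time, by dynamic programming over the partial products in $\mathrm{GL}_2(\F_q)$ along each edge. If $z$ is uniform then $G'$ is almost uniform, and so the guess is correct with probability at least $\frac s3$.

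Write $\F_{q^2}=\F_q(\omega)$ with $\omega^2\in\F_q$. Every element of $\F_q$ is a square in $\F_{q^2}$. Hence we can find $y_0,y_1\in\F_q^{3|F|}$ such that $M_e=M_e(0,0)B_e(y_0+\omega y_1)$ for all $e$, and our task is to compute $\widetilde P(y_0+\omega y_1)$. Choose $x_0\in\F_q$ uniformly, and consider the curve
\[
\zeta(x):=y_0+xy_1+(x^2-\omega^2)(u+xv),
\]
where $u,v\in\F_q^{3|F|}$ are uniform subject to $\zeta(x_0)=z(G)$. The polynomial $f=\widetilde P\circ\zeta\in\F_q[x]$ has degree at most $6n$. We know $f(x_0)$ from \eqref{e:anchor}, and we want $f(\omega)$.

Guess $f(x)$ independently for every $x\in\F_q$. Use Theorem \ref{t:sudan} to list the polynomials of degree at most $6n$ that agree with at least $\frac{sq}4$ guesses. Select a member of the list with the correct value at $x_0$, and evaluate it at $\omega$.

At a cost of $O(n^{-9})$ in probability we may suppose that $z(G)$ is uniform. Then $u,v,x_0$ are uniform and independent, so the points $\zeta(x)$ are uniform and pairwise independent. By Chebyshev's inequality, $f$ is on the list with probability $1-O(1/q)$. The list has bounded size and is independent of $x_0$. Hence the probability that another member agrees with $f$ at $x_0$ is $O(n/q)=O(n^{-9})$.
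\end{proof}

\section{The general bound: Proof of Theorem \ref{t:main}}\label{s:general}
We use the parameters
\[
k=10^8,\qquad D=\left\lceil\frac{\delta\log_2N}{4k}\right\rceil,\qquad h=kD,\qquad x=2^h,
\]
\[
m=\lfloor Nx^{-1.9}\rfloor,\qquad L=\left\lceil\frac{2\cdot10^4D}{\epsilon}\right\rceil,\qquad R=8L.
\]
Thus $x=\Theta(N^{\delta/4})$ and $m=\Theta(N^{1-0.475\delta})$. If $\epsilon\ge n^{-1/6}$ then $\log n\le2\log N$, and otherwise $\epsilon\log n=o(1)$. Since $\epsilon\le c\delta$, in both cases $\epsilon\log n\le8ckD$. Together with \eqref{e:theta}, this shows that for any absolute constant $C_1$ we can ensure, by taking $c$ small, that
\begin{equation}\label{e:par}
\theta\ge2^{-D/200}\qquad\text{and}\qquad L\ge C_1\log n.
\end{equation}

We first find the subgraph that will carry the hard instance.

\begin{lemma}\label{l:structure}
There is an invariant polynomial-time procedure which whp finds a graph $\Lambda$, a subdivision $\Gamma$ of $\Lambda$ in the core of $G=G(n,p)$, and a set $F$ of long edges contained in $\Gamma$, such that:
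\begin{enumerate}[(i)]
\item\label{i:rich} $\Lambda$ is rich, has no isolated vertices, and has between $\frac m2$ and $m$ vertices;
\item\label{i:chain} The path replacing an edge of $\Lambda$, which we call a \emph{chain}, contains exactly $2k$ members of $F$. Deleting their interiors splits it into $2k+1$ \emph{segments}, in each of which the sum of the degrees in $G$ is at most $L$;
\item\label{i:trees} For $v\in V(\Gamma)$, let $S_v$ be the set of vertices at distance less than $R$ from $v$ in $G-E(\Gamma)$. Then $S_v$ and the edges of $G-E(\Gamma)$ that meet it form a tree, and these trees are pairwise vertex-disjoint.
\end{enumerate}
\end{lemma}
\begin{proof}
Call a kernel vertex \emph{good} if it has degree three in $K$ and at most ten in $G$. Call a kernel edge \emph{light} if the degrees in $G$ of its interior vertices sum to at most $10^4/\epsilon$. The procedure will use only the core and the properties of being good, light and long, so it will be invariant.

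We analyse it in the model of Theorem \ref{t:model}, exposing the pairing of the half-edges as we go. There, a vertex of degree three in $K$ is good with probability at least $0.999$. The expected degree sum on the interior of an edge is at most $6/\epsilon$, so an edge is light with probability at least $0.999$. Until the end of Step 3, paths and distances are taken in $K$.

\smallskip\noindent\emph{Step 1: Growing trees.}
Choose a uniformly random set of $C_2m$ \emph{candidates} among the vertices of degree three, where $C_2$ is a large constant. Process them in turn, skipping any that has been reached earlier or is not good. From each of the three half-edges at a candidate, grow a tree to depth $h$. An edge leading to depth $j$ is accepted if it leads to a good vertex not reached before, and if it is long (when $D\mid j$) or light (when $D\nmid j$). We continue only along accepted edges.

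In total $O(mx)=o(N)$ edges are exposed. By \eqref{e:deg}, an edge leading to depth $j$ is therefore accepted with conditional probability at least $p_j$, where $p_j=0.99\theta$ if $D\mid j$ and $p_j=0.99$ otherwise. The exploration from one candidate runs into itself with probability $O(x^2/N)=o(1)$. Outside this event, its three trees dominate three independent branching processes. Each has one trial at the first step and two trials per individual afterwards, and trials at step $j$ succeed with probability $p_j$.

By \eqref{e:par}, the generation sizes $Z_j$ of such a process satisfy
\[
\mathbb EZ_j\ge\tfrac12\,1.98^j\,\theta^{j/D}\ge\tfrac12\,2^{0.98j}.
\]
Summing over the last common ancestor of two individuals gives
\[
\mathbb EZ_h^2\le(\mathbb EZ_h)^2\sum_{j=1}^h\frac1{\mathbb EZ_j}=O\big((\mathbb EZ_h)^2\big).
\]
By the Paley--Zygmund inequality, $Z_h\ge\frac12\mathbb EZ_h$ with probability at least an absolute positive constant. Hence, with conditional probability at least an absolute positive constant, a candidate not reached earlier obtains three trees, each with at least $\frac12x^{0.98}$ unpaired half-edges at depth $h$.

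The expected number of candidates reached before their turn is $O(m^2x/N)=o(m)$. The expected number of exposed edges that hit a previously reached vertex is $O(m^2x^2/N)=O(mx^{0.1})$. So whp only $o(m)$ trees lose more than $x^{0.9}$ unpaired half-edges to later explorations. For large $C_2$ we can therefore whp select $m$ candidates, the \emph{roots}, and in each of their $3m$ trees a \emph{group} of exactly $\lceil x^{0.97}\rceil$ unpaired half-edges at depth $h$.

\smallskip\noindent\emph{Step 2: Joining the trees.}
While at least $\frac m{100}$ groups are unused, take the first unused group. Expose the partners of its half-edges one at a time, until a partner lies in another unused group. If this happens, the two groups are \emph{matched} and both become used. Otherwise the first group \emph{fails} and becomes used.

No half-edge of an unused group is ever paired. Hence a group fails with probability at most $\exp(-\Omega(mx^{1.94}/N))=o(1)$, and if it is matched, then its partner is uniform among the other unused groups. The matched pairs define a multigraph of maximum degree at most three on the roots. Whp it has at least $1.49m$ edges, and by Lemma \ref{l:sparse} it satisfies \eqref{e:sparse}. Discard the pairs whose joining edge is not light. Whp at least $1.48m$ remain.

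Each remaining pair gives a chain, consisting of two tree paths with $h$ edges each and the joining edge. Distinct chains meet only at roots. The members of $F$ on a chain will be the edges leading to depths $D,2D,\dots,kD$ on either side. A segment has at most $D$ kernel vertices, all good, and at most $D$ kernel edges, all light. This gives \ref{i:chain}.

\smallskip\noindent\emph{Step 3: Isolating the chains.}
Put $J=h/5$. Delete every chain for which one of the following holds:
\begin{enumerate}[(a)]
\item The vertices within distance $3h$ of one of its roots span a cycle, possibly a loop or a double edge;
\item It is within distance $2J$ of a chain from which it is vertex-disjoint;
\item Some path with $J$ edges, of total length at most $R$, starts on the chain and is otherwise disjoint from it.
\end{enumerate}
This takes polynomial time, as (c) need only be tested when the relevant neighbourhood is a tree.

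We bound the number of deleted chains by first moment calculations that ignore Steps 1 and 2. They use only that the candidates are independent of the pairing. By \eqref{e:deg}, each interior vertex of a path with $O(h)$ edges contributes a factor of at most $3$ to the expected number of such paths. The factor is at most $2+O(h/N)$ if the vertex must have degree three. A vertex at which three paths meet contributes a bounded factor.

A candidate as in (a) is the start of a path with at most $6h$ edges whose end is joined back to the path by one more edge. This has probability $O(h^23^{6h}/N)=o(1)$, since $3^{6h}\le x^{10}=O(N^{5/8})$.

Every chain with distinct roots is a path between two candidates with $2h+1$ edges, all of whose vertices have degree three. The expected number of such paths is $O(m^2x^2/N)=O(mx^{0.1})$. The expected number of disjoint pairs of them joined by a path with at most $2J$ edges is
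\[
O\left((mx^{0.1})^2\,\frac{h^2\,3^{2J}}{N}\right)=O\big(mh^2x^{0.2+0.64-1.9}\big)=o(m).
\]
Finally, $J$ given edges have total length at most $R$ with probability at most
\[
\binom RJ(1-\mu)^J\le\left(\frac{e\epsilon R}{J}\right)^J\le12^{-J},
\]
by the choice of $k$. So the expected number of configurations as in (c) is $O(mx^{0.1}h\,4^{-J})=o(m)$.

Thus whp $o(m)$ chains are deleted. Let $\Gamma$ be the union of the remaining chains, and let $\Lambda$ be the graph they define on their roots. It is simple by (a), and it has at least $1.4m$ edges. This gives \ref{i:rich}.

It remains to check \ref{i:trees}. Suppose that a path in $K$ with at most $2J$ edges, none of them in $\Gamma$, joins two distinct vertices of $\Gamma$. If these lie on vertex-disjoint chains, then (b) applies. Otherwise they lie on one chain, or on two chains with a common root, and (a) applies. So there is no such path. Together with (a), this shows that the paths with at most $J$ edges that start at the kernel vertices of $\Gamma$ and avoid its edges form disjoint trees. By (c), each such path with exactly $J$ edges has length greater than $R$. Subdividing the edges and adding the pendant trees now gives \ref{i:trees}.
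\end{proof}

The subgraph $\Gamma$ is still attached to the rest of the giant component in many places. The next lemma shows that this has almost no effect.

\begin{lemma}\label{l:amplify}
Let $\Lambda,\Gamma,F$ be as in Lemma \ref{l:structure}. There is a number $W>0$ with the following property. Given matrices $Y=(Y_e)_{e\in E(\Lambda)}$ with integer entries in $[1,2^{3L}]$, we can compute in polynomial time, using only $\Gamma$, $F$ and $G_F$, rational matrices $M$ with entries of $O(n)$ bits such that, uniformly in $Y$,
\[
P(M)=(1+o(1))\,W\,Z_\Lambda(Y).
\]
\end{lemma}
\begin{proof}
Let $S$ be the union of the sets $S_v$ over the vertices $v$ of the segments, and fix an independent set $\tau$ of $G_F-S$. Consider the independent subsets of $S_v$ that are compatible with $\tau$. Let $a_v(\tau)$ be the number that omit $v$, and let $\lambda_v(\tau)a_v(\tau)$ be the number that contain $v$. We claim that
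\begin{equation}\label{e:decay}
2^{-d_G(v)}\le\lambda_v(\tau)\le1\qquad\text{and}\qquad\left|\log\frac{\lambda_v(\tau)}{\lambda_v(\emptyset)}\right|\le4n2^{-R}.
\end{equation}

Indeed, root the tree on $S_v$ at $v$, and let $\rho(u)$ be the corresponding ratio for the subtree below $u$. At depth $R-1$ we have $\rho(u)\in\{0,1\}$. At smaller depths,
\[
\rho(u)=\prod_{u'\text{ a child of }u}\frac1{1+\rho(u')}.
\]
Each factor lies in $[\frac12,1]$, which gives the first assertion. It also shows that, when $\tau$ is changed, the absolute changes in $\log\rho$ at depth $R-2$ sum to at most $n$. The function $y\mapsto\log(1+e^y)$ is $\frac12$-Lipschitz for $y\le0$, so this sum at least halves from each level to the one above. This proves \eqref{e:decay}.

Assign each root to one of its chains. For a segment $w_1,\dots,w_j$ define
\[
T(\tau):=\diag(1,\lambda_{w_1}(\tau))\,X\,\diag(1,\lambda_{w_2}(\tau))\cdots X\,\diag(1,\lambda_{w_j}(\tau)),
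\]
where the factor of a root is omitted unless the root is assigned to this chain. Along a chain, denote the matrices of the segments by $T_0(\tau),\dots,T_{2k}(\tau)$, and those on the members of $F$ by $M_1,\dots,M_{2k}$. By Lemma \ref{l:structure}\ref{i:trees}, once $\tau$ is fixed, the sets $S_v$ interact only along $\Gamma$. Hence
\begin{equation}\label{e:mixture}
P(M)=\sum_\tau\Big(\prod_va_v(\tau)\Big)Z_\Lambda(Y^\tau),
\end{equation}
where the matrix of $Y^\tau$ on a chain is $T_0(\tau)M_1T_1(\tau)\cdots M_{2k}T_{2k}(\tau)$.

Put $T_i=T_i(\emptyset)$, which is computed by the recursion above. Since the sets $S_v$ are disjoint, its entries have $O(n)$ bits. On the chain of $e\in E(\Lambda)$ choose
\[
M_1=T_0^{-1}Y_eT_1^{-1},\qquad M_i=T_i^{-1}\quad(2\le i\le2k).
\]
By Lemma \ref{l:structure}\ref{i:chain} and \eqref{e:decay}, the entries of $T_i$ are at most $2^L$, and $|\det T_i|\ge2^{-L}$. So the entries of $T_i^{-1}$ have absolute value at most $2^{2L}$, and those of $T_i(\tau)-T_i$ have absolute value at most $8Ln2^{L-R}$. Consequently, both $T_i^{-1}T_i(\tau)$ and $T_i(\tau)T_i^{-1}$ differ entrywise from the identity by at most
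\[
16Ln\,2^{3L-R}\le2^{-4L},
\]
where we used \eqref{e:par}. Since $k$ is constant,
\[
Y_e^\tau=\big(T_0(\tau)T_0^{-1}\big)\,Y_e\,\prod_{i=1}^{2k}\big(T_i^{-1}T_i(\tau)\big)
\]
differs entrywise from $Y_e$ by $O(2^{-L})$. The entries of $Y_e$ are at least one, and $m2^{-L}=o(1)$. Hence $Z_\Lambda(Y^\tau)=(1+o(1))Z_\Lambda(Y)$, uniformly in $\tau$ and $Y$. The coefficients in \eqref{e:mixture} are positive, and we let $W$ be their sum.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Apply Theorem \ref{t:pcp} to the formula, obtaining a graph $H_0$ with $o(m/\log m)$ edges. Sample $G=G(n,p)$, apply Lemma \ref{l:structure}, and put $m'=|V(\Lambda)|$. Let $H$ consist of as many disjoint copies of $H_0$ as the bound in Theorem \ref{t:minor} allows, and find $H$ as a minor of $\Lambda$. Then $\mc(H)\ge\frac12|E(H)|\ge\frac{c_*m'}{12\log n}$.

Define the \emph{score} of $\sigma\in\{0,1\}^{V(\Lambda)}$ as follows. Fix a spanning tree in each branch set. An edge of such a tree scores $3$ if its ends agree. For each edge of $H$, fix an edge of $\Lambda$ between the two branch sets. It scores $1$ if its ends differ. In all other cases an edge scores $0$.

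Making $\sigma$ constant on a branch set on which it is not constant gains at least $3$ and loses at most $3$. Hence an assignment whose score is within $b$ of the maximum yields a cut of $H$ of size at least $\mc(H)-b$.

Let $Y_e(i,j)=2^{Ly}$, where $y$ is the score of $e$ when its ends have states $i,j$. Then
\[
Z_\Lambda(Y)=\sum_\sigma2^{L\cdot\mathrm{score}(\sigma)}.
\]
We fix the states of the vertices one at a time. For a vertex $u$ and $i\in\{0,1\}$, let $Y^{u,i}$ be obtained by replacing $Y_{uv}(\sigma_u,\sigma_v)$ with $Y_{uv}(i,\sigma_v)$ on each edge at $u$. Then
\[
Z_\Lambda(Y^{u,0})+Z_\Lambda(Y^{u,1})=2Z_\Lambda(Y).
\]
Use Lemma \ref{l:amplify} and Proposition \ref{p:self} to estimate $WZ_\Lambda(Y^{u,i})$ for both values of $i$. Give $u$ the state with the larger estimate, and continue with the corresponding matrices.

With probability at least $\frac s2-o(1)$, the structures above are found and all $2m'$ queries are answered correctly. In that case $Z_\Lambda$ decreases by a factor of at most $2$ in each step. The final assignment $\sigma$ therefore satisfies
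\[
2^{m'}2^{L\cdot\mathrm{score}(\sigma)}\ge2^{-m'}\max_{\sigma'}2^{L\cdot\mathrm{score}(\sigma')}.
\]
We obtain a cut of $H$ of size at least $\mc(H)-2m'/L$. This is at least $(1-\gamma_0)\mc(H)$ if $C_1$ in \eqref{e:par} is large enough. On some copy of $H_0$ the cut then has size at least $(1-\gamma_0)\mc(H_0)$.

Repeat the whole procedure $O(1/s)$ times and keep the largest cut of $H_0$ that is found. By Theorem \ref{t:pcp}, this decides the formula with probability at least $\frac23$.
\end{proof}

\section{Closer to the critical window: Proofs of Theorem \ref{t:count} and Corollary \ref{c:exp}}\label{s:weak}
When $\epsilon\le c/\log n$ we can detach a rich graph completely, and the approximation in Lemma \ref{l:amplify} is replaced by an identity.

\begin{proof}[Proof of Theorem \ref{t:count}]
Sample $G=G(n,p)$. Let $U$ be the set of vertices of degree three in $K$ whose edges are all long and lead to three distinct neighbours. Let $\Lambda=K[U]$, and let $F$ be the set of kernel edges that meet $U$. These choices are invariant.

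We claim that whp $\Lambda$ is rich and has at least $N/2$ vertices. For small $c$, \eqref{e:theta} gives $\theta\ge1-10^{-4}$. By \eqref{e:deg}, the expected number of loops and double edges in the model is bounded, and whp at most $d(K)/100$ half-edges lie outside $U$. Hence $3|U|\ge0.99\,d(K)$, and $\Lambda$ has at least $1.4|U|$ edges. If we expose the partners of the half-edges of a set $W$ one at a time, we see that Lemma \ref{l:sparse} applies to the multigraph induced on the vertices of degree three. This proves the claim.

In $G_F$, the pendant tree of each $u\in U$ is a component. Given matrices $Y$ on the edges of $\Lambda$, put the all-ones matrix on the other members of $F$. Then, for each $u\in U$, multiply one matrix at $u$ by $\Delta_u^{-1}$ on the side of $u$. The resulting family $M$ satisfies
\[
P(M)=W\,Z_\Lambda(Y),
\]
where $W$ is the number of independent sets in the rest of $G_F$. Taking every $Y_e$ to be the all-ones matrix determines $W$. Thus Proposition \ref{p:self} evaluates $Z_\Lambda$ exactly.

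Let $H$ be the incidence graph of the variables and clauses of the formula. For small $c$, Theorem \ref{t:minor} finds $H$ as a minor of $\Lambda$. Put identity matrices on spanning trees of the branch sets, and all-ones matrices on the unused edges. In this way we can evaluate $Z_H$ at any integer matrices with entries of $O(\log n)$ bits.

View each literal $l$ as a polynomial $y_i$ or $1-y_i$. The number of satisfying assignments is the sum, over Boolean $y$, of
\[
\Phi(y):=\prod_{\text{clauses }C}\Big(1-\prod_{l\in C}(1-l(y))\Big)=\prod_{\text{clauses }C}\ \sum_{z_C\in\{0,1\}}(-1)^{z_C}\prod_{l\in C}\big(1-z_C\,l(y)\big).
\]
This sum is a value of $Z_H$. Up to a known power of two, so is every partial sum in which some of the variables are fixed to integers.

These partial sums are all that the prover needs in the sum-check protocol \cite{LFKN} for $\sum_y\Phi(y)$. Run the protocol with challenges drawn from $\{1,\dots,n^2\}$, and let the evaluation procedure act as the prover. This takes $O(n)$ queries. With probability at least $\frac s2-o(1)$ all answers are correct, and the true count is accepted. Whatever the answers are, a false count is accepted with probability $O(1/n)$. We repeat the whole procedure $O(1/s)$ times and output an accepted count.
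\end{proof}

\begin{proof}[Proof of Corollary \ref{c:exp}]
Since $N=(\log n)^{\omega(1)}$, factors polynomial in $n$ do not affect the exponents.

Suppose that a successful algorithm runs in time $\exp(O(N^a))$. Given a formula with $\ell$ clauses, take the least $n$ with $N^{1-\delta}\ge\ell$. Then $N=O(\ell^{1/(1-\delta)})$, and Theorem \ref{t:main} gives $\alpha\le a/(1-\delta)$. We may take $\delta=\epsilon/c$ in (i), and $\delta$ arbitrarily small in (ii). In the same way, Theorem \ref{t:count} gives $\beta\le a$ in (iii).

It remains to show that $\kappa\le\beta$. Whp the kernel has $O(N)$ edges, and every component other than the largest is a tree or unicyclic, and so can be handled in polynomial time. The number of independent sets of the largest component is a sum over $\{0,1\}^{V(K)}$ of products of $O(N)$ factors. The factors are entries of the matrices $\Delta_v$ and of the transfer matrices, which are defined for loops by the same formula.

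For each prime $q\le n^2$, reduce these entries modulo $q$. For each factor introduce $\lceil\log_2q\rceil$ Boolean variables, and require them to encode a number smaller than the value of that factor. The reduced sum is then the number of satisfying assignments of a circuit of size $O(N\log n)$, and hence of a $3$-CNF formula with $O(N\log n)=N^{1+o(1)}$ clauses. Counting these assignments and applying the Chinese remainder theorem gives $i(G)$.
\end{proof}

\section{Discussion}\label{s:discussion}
Our results concern exact counting. The self-correction in Section \ref{s:self} tolerates many wrong answers, but it needs the remaining ones to be exact.

For constant $\epsilon$, Theorem \ref{t:main} falls short of the tree-width by a factor of $n^{O(\epsilon)}$. The loss arises because only a proportion $n^{-\Theta(\epsilon)}$ of the kernel edges are long. For the same reason, the proof is restricted to small $\epsilon$.

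\begin{question}
Suppose that $\alpha=1$. Does every successful algorithm for $G\left(n,\frac dn\right)$ need time $\exp(n^{1-o(1)})$, for each fixed $d>1$?
\end{question}

Lemma \ref{l:amplify} gives only approximate values, which is why $\alpha$ appears in place of $\beta$ in the general lower bound.

\begin{question}
Does $\kappa=\beta$ hold in Corollary \ref{c:exp} for every $\epsilon=o(1)$?
\end{question}

Finally, the argument depends on the count being sensitive to the positions of pendant leaves. The number of proper colourings is not, and it would be interesting to know whether its typical-case complexity is also governed by the tree-width.

\end{document}
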